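# TOPOLOGICAL STABILITY OF COMPOSITE MAPPINGS IN ALL DIMENSIONS

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION

Having found that differentiably stable mappings are not dense in general, Thom proposed that density is restored if homeomorphisms are admitted as changes of coordinates (see [20]). Mather proved this for proper mappings [12,13] (cf. [6]). The same question arises for a composite $M\to N\to P$, where the three manifolds are to be transformed simultaneously, and more generally for a diagram of mappings. Stability of diagrams was studied in the 1970's by Baas [1] and Dufour [5], among others. Density cannot be expected for diagrams with cycles [17] or with diverging arrows [5], so the problem concerns *convergent* diagrams. Nakai proved that generic convergent diagrams of proper mappings are topologically stable, under a hypothesis on the dimensions of the manifolds [15]. His proof requires that finite determinacy of germs of diagrams, with respect to a generalization of contact equivalence, hold in general. In [16] he determined such "nice" dimensions for certain diagrams, using the nice and semi-nice ranges of Mather and Wall. As far as we know, the problem has remained open in arbitrary dimensions, even for a composite of two mappings.

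In this article, we prove density with no hypothesis on the dimensions (Theorem 1.2). We do not use finite determinacy of germs. We show instead that Whitney regularity of a sufficiently large deformation of a diagram is determined by a finite jet at finitely many points (Lemma 6.1).

Manifolds are smooth ($\mathcal C^\infty$), second countable and without boundary. Their components may have different, but bounded, dimensions. Spaces of mappings have the Whitney $\mathcal C^\infty$ topology.

**Definition 1.1.** *Consider a finite rooted tree, with a manifold $M_v$ at each vertex. If $v$ is not the root, let $v^+$ be the next vertex towards the root. A convergent diagram is a collection of smooth mappings $\varphi_v:M_v\to M_{v^+}$. It is proper if every $\varphi_v$ is proper. It is topologically stable if, for each $(\psi_v)$ in some neighbourhood of it, there are homeomorphisms $h_v$ of the $M_v$ such that $\psi_v\circ h_v=h_{v^+}\circ\varphi_v$ for every edge.*

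**Theorem 1.2.** *For every finite rooted tree and all manifolds $M_v$, the topologically stable diagrams form an open dense subset of the space of proper convergent diagrams.*

Openness is immediate from the definition. The homeomorphisms that we construct are isotopic to the identity, so they preserve components. We can therefore replace the manifolds at a given distance from the root by their disjoint union, and consider only *chains*
$$M_1\to M_2\to\cdots\to M_r .$$
The geometric content of Theorem 1.2 is the following. (Thom mappings are defined in §2.)

**Theorem 1.3.** *Every nonempty open set of proper chains contains a nonempty open set $\mathcal N$ with the following property. For each smooth finite-dimensional family $(\psi_t)_{t\in T}$ in $\mathcal N$, the manifolds $T\times M_i$ have Whitney stratifications such that the induced mappings $T\times M_i\to T\times M_{i+1}$ are Thom mappings and all strata project submersively to $T$.*

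**Corollary 1.4.** *Let $M,P,Q$ be compact manifolds. For an open dense set of $h\in\mathcal C^\infty(M\times Q,P)$, the family $h(\cdot,q)$, $q\in Q$, is topologically stable. That is, every nearby family is equivalent to it by homeomorphisms of $M\times Q$ and $P\times Q$ covering a common homeomorphism of $Q$.*

To deduce the corollary, approximate the chain $M\times Q\to P\times Q\to Q$ defined by $h$ by a stable chain $(F,p)$. Then $\alpha=(\mathrm{pr}_M,p\circ F)$ and $\beta=(\mathrm{pr}_P,p)$ are diffeomorphisms close to the identity. The chain $(\beta F\alpha^{-1},\mathrm{pr}_Q)$ is stable, and comes from a family close to $h$.

*Remark 1.5.* Properness cannot be omitted from Theorem 1.2, even for a single mapping [11].

*Remark 1.6.* The sets $K(f,y)$ of §4 are a variant of Nakai's critical sets of a diagram [15]. Raising the order of jets to increase the codimension of an exceptional set is a method of Thom [19] and Varchenko [21]. An induction on the dimension of subanalytic sets, using jets of increasing order at boundedly many points of each fibre, appears in Bierstone, Milman and Pawłucki [3, §§5,6]. For interpolation at coalescing points, see Glaeser [7].

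## 2. STRATIFICATIONS AND SUBANALYTIC SETS

Let $S,Y$ be submanifolds of a Euclidean space, and let $y\in Y$. We say that $S$ is *(b)-regular over $Y$ at $y$* if the following holds. Whenever $x_\nu\in S$ and $y_\nu\in Y$ tend to $y$, $x_\nu\ne y_\nu$, and both the lines $\mathbb R(x_\nu-y_\nu)$ and the planes $T_{x_\nu}S$ converge, the limit plane contains the limit line. This implies *condition (a)*: every such limit plane contains $T_yY$. Condition (b) is preserved by transverse intersections and by inverse images under submersions [6,14].

A *Whitney stratification* is a locally finite partition into submanifolds, each (b)-regular over the others. A smooth mapping $F$ between Whitney stratified sets is a *Thom mapping* if it takes each stratum submersively into a stratum and, whenever points $x_\nu$ of a stratum $S$ tend to a point $y$ of a stratum $Y$, every limit of the spaces $\ker d_{x_\nu}(F|S)$ contains $\ker d_y(F|Y)$.

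**Theorem 2.1** (Thom's second isotopy lemma; see [12,20], [6, Ch. II]). *Let $A_1\to\cdots\to A_r\to T$ be proper smooth mappings, where the $A_i$ are Whitney stratified closed subsets of manifolds and $T$ is a manifold. Assume that each $A_i\to A_{i+1}$ is a Thom mapping, and that each stratum of $A_r$ maps submersively to $T$. Then the chain $A_1\to\cdots\to A_r$ is locally topologically trivial over $T$.*

Subanalytic sets are stable under Boolean operations, closure and proper analytic images. Hence a set defined from subanalytic sets by quantifiers over bounded variables is subanalytic [2,9]. We use the elementary properties of their dimension, and two further facts.

**(2.2)** The set of points near which a subanalytic set is a $\mathcal C^\infty$ submanifold of a given dimension is subanalytic, and near these points the set is an analytic submanifold (Tamm [18]; cf. [2, §7]).

**(2.3)** If $S,Y$ are disjoint subanalytic submanifolds, the points of $Y$ at which $S$ is not (b)-regular over $Y$ form a subanalytic set which is nowhere dense in $Y$ [9,22].

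## 3. POLYNOMIAL FAMILIES

Fix a proper chain $\varphi$. We can assume that $M=M_1\sqcup\cdots\sqcup M_r$ is a closed analytic submanifold of $\mathbb R^N$. Let $\pi:\Omega\to M$ be the analytic normal retraction of a tubular neighbourhood. Put
$$\mathcal E=\mathcal C^\infty(M\setminus M_r,\mathbb R^N).$$
This is a Baire space in which the analytic mappings are dense [8,10]. We regard $\varphi$ as an element of $\mathcal E$. An element of $\mathcal E$ is *$k$-flat* on a set if its $k$-jet vanishes there.

A *box* centred at $f^0$ is a set
$$\{f\in\mathcal E:\ |j^q(f-f^0)(x)|<\varepsilon(x)\text{ for all }x\},$$
where $\varepsilon$ is positive and continuous. We call $q$ its *order*. Boxes form a basis of the topology.

All our boxes $\mathcal U$ will lie in a fixed box centred at $\varphi$. We take the latter so small that, for each of its elements $f$, the mapping $\bar f=\pi\circ f$ is defined, takes $M_i$ to $M_{i+1}$, and satisfies $|\bar f-\varphi|<1$. Thus $\bar f$ is a proper chain. The *images* of $x$ are $\bar f(x),\bar f^2(x),\dots$. We say that $x$ lies *above* itself and above each of its images.

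A *family* $F=(f_t)_{t\in T}$ consists of elements $f_t\in\mathcal U$ such that $f_t(x)$ is smooth in $(t,x)$. Here $T$ is open in a Euclidean space, possibly a point. The mapping $\bar F(t,x)=(t,\bar f_t(x))$ is proper. We write $\partial_uf_t\in\mathcal E$ for the derivative with respect to $t$ in the direction $u$. The *trace* in $F$ of a set $A\subset\mathcal U\times M$ is $\{(t,x):(f_t,x)\in A\}$.

For $C\subset M$, let $C^*$ be the set of initial points of sequences $z_0,\dots,z_l$ $(l\ge0)$ in consecutive manifolds $M_i$ such that $z_l\in C$ and $|z_{j+1}-\varphi(z_j)|\le1$. It contains every point above $C$, for every $f\in\mathcal U$. The operation $C\mapsto C^*$ preserves compactness, and local finiteness of collections of sets. For a smooth function $\chi$ on $M$ with compact support, put
$$V_\chi=\{x\in M:\ \chi=1\text{ near }\{x\}^*\}.$$
Then $V_\chi$ is open and $V_\chi^*=V_\chi$. Every compact set lies in some $V_\chi$.

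Let $\mathcal P_d$ be the space of tuples $a=(a^1,\dots,a^{r-1})$ of polynomial mappings $\mathbb R^N\to\mathbb R^N$ of degree $\le d$. Such a tuple defines the element of $\mathcal E$ equal to $a^i$ on $M_i$. A *polynomial family of degree $d$ centred at $f$* is a family
$$f+\chi a,\qquad a\in B,$$
where $B$ is a ball about $0$ in $\mathcal P_d$. *We consider it only over $B\times V_\chi$.* It is *analytic* if $f$ is analytic on $V_\chi$. A polynomial family can be recentred at any of its members.

For sets of at most $e$ points, $W_\nu\to W$ means that suitable enumerations, with repetitions allowed, converge. Put
$$m(k,e)=2Ne(k+1).$$

**Lemma 3.1.** *Let $W_\nu\to W$ be subsets of $M\setminus M_r$ with at most $e$ points, and let $m=m(k,e)$. For large $\nu$ there are linear mappings $H_\nu,H:\mathcal E\to\mathcal P_m$ such that:*

(1) *$h-H_\nu h$ is $k$-flat on $W_\nu$, and $h-Hh$ is $k$-flat on $W$.*

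(2) *If $h_\nu\to h$ in $\mathcal C^m$ on compact sets, then $H_\nu h_\nu\to Hh$.*

(3) *If $h$ is $m$-flat on $W$, then $Hh=0$.*

*Proof.* We treat each $M_i$ separately. In each variable of $\mathbb R^N$, take as nodes the corresponding coordinates of the enumerated points of $W_\nu$, each repeated $k+1$ times. Let $I_\nu$ be the tensor product of the resulting Hermite interpolation operators. Define $I$ in the same way from $W$.

These operators have values of degree $\le m$, and reproduce $k$-jets on $W_\nu$ and $W$, respectively. By Newton's formula and the integral formula for divided differences [4], the interpolant is jointly continuous in the nodes and in the function, taken in $\mathcal C^m$. Moreover, $I$ depends only on the $m$-jets on a finite grid containing $W$.

Choose a smooth function $\theta$ with compact support in $\pi^{-1}(M_i)$, equal to $1$ near $W$ and to $0$ near the other grid points. Put $H_\nu h=I_\nu(\theta\cdot h\circ\pi)$ and $Hh=I(\theta\cdot h\circ\pi)$. $\square$

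In particular, $\mathcal P_{m(k,e)}$ realizes arbitrary $k$-jets at any $e$ points.

## 4. CRITICAL POINTS OF A CHAIN

A *labelling of level $n$* on a box $\mathcal U$ is a bounded function
$$c:\mathcal U\times(M_1\cup\dots\cup M_n)\to\mathbb N$$
such that, for $i<n$, the level sets of each $c(f,\cdot)$ in $M_i$ are submanifolds. Let $E(f,x)$ denote the tangent space at $x$ to the level set through $x$.

A point $x\in M_i$, $i<n$, is *critical* for $f$ if
$$d\bar f\,(E(f,x))\ne T_{\bar f(x)}M.$$
For $y\in M_i$, $i\le n$, define recursively
$$K(f,y)=\{y\}\cup\bigcup\{K(f,x):\ x\text{ critical},\ \bar f(x)=y\}.$$
We write $(f,y)\sim_k(g,y)$ if $K(f,y)=K(g,y)$ and $f-g$ is $k$-flat on $K(f,y)\setminus\{y\}$.

The *type* of $x$ records the values of $c$ at $x$ and at its images up to $M_n$, and which of these points (other than the last) are critical. In a family, a *class* is the set of points of $T\times M_i$ of a given type. Restricting $c$, we obtain types and classes of each level less than $n$.

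**Definition 4.1.** *A family is regular at $(t,y)\in T\times M_n$ if this point has a neighbourhood $O$ with the following properties, where $j=c(f_t,y)$.*

(R1) *We have $c\le j$ on $O$, and $Z=O\cap\{c=j\}$ is a submanifold of codimension $j$. There are finitely many smooth mappings $x^\alpha:Z\to M$, with everywhere distinct values and each of constant type, such that $K(f_{t'},y')=\{x^\alpha(t',y')\}_\alpha$ on $Z$.*

(R2) *Above $O$, the classes are submanifolds, and are (b)-regular over each of the submanifolds $Z^\alpha=\{(t',x^\alpha(t',y')):(t',y')\in Z\}$.*

*Regularity at a point of $T\times M_i$, $i<n$, is defined using the types of level $i$.*

**Definition 4.2.** *A labelling of level $n$ is good if there are integers $s,k,d\ge1$ such that, for all $i\le n$:*

(G1) *Every family is regular at every point of $T\times M_i$, and the level sets of $c$ in $T\times M_i$ project submersively to $T$.*

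(G2) *$\#K(f,y)\le s$ for all $f\in\mathcal U$ and $y\in M_i$.*

(G3) *If $y\in M_i$ and $(f,y)\sim_k(g,y)$, then $c(f,y)=c(g,y)$ and $E(f,y)=E(g,y)$.*

(G4) *In every analytic polynomial family of degree $\ge d$, the level sets of $c$ are subanalytic in $B\times(V_\chi\cap M_i)$.*

By (G1) with $T$ a point, $E(f,y)$ is also defined on $M_n$. If $n<r$, a good labelling of level $n$ therefore determines critical points in $M_n$, and sets $K(f,y)$ for $y\in M_{n+1}$.

The zero function is a good labelling of level $1$. In §§5 and 6 we prove:

**Proposition 4.3.** *Let $2\le n\le r$. A good labelling of level $n-1$ extends, on some smaller box, to a good labelling of level $n$.*

We first describe the classes. Let $S(t,x)$ be the class of $(t,x)$. Let $W(f,x)$ be the union of the sets $K(f,z)$, where $z$ runs over $x$ and its images up to $M_n$.

**Lemma 4.4.** *Let $c$ be a labelling of level $n$ which is good at level $n-1$, and let $F$ be a family.*

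(1) *The critical points form a closed subset of $T\times M_i$, $i<n$. If $(t_\nu,y_\nu)\to(t,y)$, all accumulation points of the sets $K(f_{t_\nu},y_\nu)$ lie in $K(f_t,y)$.*

(2) *Assume (R1) at $(t,y)\in T\times M_n$, and let $x$ lie above $y$. Near $(t,x)$, the class $S(t,x)$ is a submanifold. Its codimension depends only on the type of $x$ and the dimensions of $M$ at $x$ and its images. Along this submanifold, $W(f_{t'},x')$ consists of distinct smoothly varying points.*

(3) *If moreover $x\ne y$, then $\bar F:S(t,x)\to S(t,\bar f_t(x))$ is a submersion at $(t,x)$. It is a local diffeomorphism if $x$ is critical.*

*Proof.* Let $x\in M_i$, $i<n$, and let $L\subset T\times M_i$ be the level set of $c$ through $(t,x)$. Since $L\to T$ is a submersion, $x$ is noncritical exactly when $\bar F:L\to T\times M_{i+1}$ is a submersion at $(t,x)$. The level sets satisfy condition (a), by (R2) at level $i$. So being noncritical is an open condition, and (1) follows.

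We prove (2) and (3) by descending induction on $i$. For $x=y$, use (R1). If $x$ is noncritical, then near $(t,x)$,
$$S(t,x)=L\cap\bar F^{-1}\big(S(t,\bar f_t(x))\big),\tag{4.5}$$
which is an inverse image under a submersion.

If $x$ is critical, let $z$ be its first noncritical image, or $z=y$ if there is none. Then $x$ and $\bar f_t(x)$ belong to $K(f_t,z)$. By (R1) at $(t,z)$, their classes are locally the images of $S(t,z)$ under two of the sections $(t',z')\mapsto(t',x^\alpha(t',z'))$. So $\bar F$ is a local diffeomorphism between them.

These descriptions also give the codimension. Finally, $W(f_t,x)$ is the disjoint union of $K(f_t,y)$ and the sets $K(f_t,z)$ for the noncritical points $z\ne y$ among $x$ and its images. Each of these sets varies smoothly, by (R1). $\square$

**Proposition 4.6.** *Let $c$ be a good labelling of level $r$. In every family, the classes form Whitney stratifications of the $T\times M_i$, they project submersively to $T$, and each $\bar F:T\times M_i\to T\times M_{i+1}$ is a Thom mapping.*

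*Proof.* There are finitely many types. By Lemma 4.4, it remains to check condition (b) and the condition on kernels at a point $(t,x)\in T\times M_i$.

For (b) we use descending induction on $i$. If $x\in K(f_t,y)$ with $y\in M_r$, then (R2) applies. Otherwise, let $z\in M_l$, $l<r$, be the first noncritical point among $x$ and its images. Let $\Phi:T\times M_i\to T\times M_{l+1}$ be the composite mapping. Near $(t,x)$, every class has the form $S'\cap\Phi^{-1}(S'')$, where $S'$ is a class of level $l$ and $S''$ is a class in $T\times M_{l+1}$. The $S'$ satisfy (b) at $(t,x)$ by (R2) at level $l$, and the $S''$ satisfy (b) by induction. The restriction of $\Phi$ to the class of level $l$ through $(t,x)$ is a submersion. The intersection is therefore transverse, and (b) follows.

If $x$ is critical, the kernel of $d\bar F$ on $S(t,x)$ is zero, and there is nothing to check. Suppose that $x$ is noncritical. By (4.5), at all nearby points the kernel on the class equals the kernel on the level set of $c$. A limit $\tau$ of tangent planes to level sets contains $T_{(t,x)}L$, so $d\bar F|\tau$ is surjective. Hence the kernels converge to $\ker(d\bar F|\tau)$, which contains $\ker d_{(t,x)}(\bar F|L)$. $\square$

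## 5. PRESCRIBING THE CRITICAL POINTS

Throughout §§5 and 6, $c$ is a good labelling of level $n-1$, and $k_0$ is the integer $k$ of (G3). Thus:

**(5.1)** If $x\in M_i$, $i<n$, $(f,x)\sim_{k_0}(g,x)$, and $f-g$ is $1$-flat at $x$, then $c(f,x)=c(g,x)$, and $x$ is critical for both $f$ and $g$ or for neither.

Induction on $i$, using (G3), gives two consequences. First, $c(f,\cdot)$ and $K(f,\cdot)$ on $M_i$ depend only on the restriction of $f$ to $M_1\cup\dots\cup M_{i-1}$. Secondly, if $f=g$ near $\{y\}^*$, then $(f,y)\sim_k(g,y)$ for every $k$.

A finite set $W\subset M_1\cup\dots\cup M_n$ is *saturated* for $f$ if $K(f,x)\subset W$ for all $x\in W$. Put $W^\circ=W\setminus M_n$. For such a set, we write *$g\equiv_kf$ on $W$* if $g-f$ is $k$-flat on $W^\circ$ and $K(g,x)=K(f,x)$ for all $x\in W$.

Interpolation can create new critical points above $W$. The next lemma removes them.

**Lemma 5.2.** *Let $k\ge k_0$ and $f,g\in\mathcal U$. Let $W\subset V_\chi$ be saturated for $f$, with at most $e$ points, and suppose that $g-f$ is $k$-flat on $W^\circ$. Then there are arbitrarily small $a\in\mathcal P_{m(k,e)}$, with $a^i=0$ for $i\ge n$, such that $g+\chi a\equiv_kf$ on $W$.*

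*Proof.* We take $a^i=q_iv_i$, where $v_i\in\mathbb R^N$ is small and
$$q_i(z)=\prod_{w\in W\cap M_i}|z-w|^{2k}.$$
This does not change the $k$-jets on $W^\circ$.

Suppose that $v_1,\dots,v_{i-1}$ have been chosen so that $K(g+\chi a,x)=K(f,x)$ for $x\in W\cap M_i$. (For $i=1$, this is automatic.) The level sets $L$ of $c(g+\chi a,\cdot)$ in $M_i$ are now fixed. For $z\in(L\cap V_\chi)\setminus W$, the mapping
$$(z,v)\mapsto\pi\big(g(z)+q_i(z)v\big)$$
is a submersion. By parametric transversality, for almost every small $v_i$, no critical point in $M_i\setminus W$ is mapped into $W$. By (5.1), the points of $W\cap M_i$ which are critical are the same as for $f$, and they have the same images. Since $W$ is saturated, the sets $K$ agree on $W\cap M_{i+1}$. $\square$

The lemma also holds with $n-1$ in place of $n$.

**Lemma 5.3.** *Let $k\ge k_0$ and $m=m(k,e)$. Suppose that $f_\nu,f,g\in\mathcal U$ and that $f_\nu\to f$ in $\mathcal C^m$ on compact sets. Let $W_\nu$ be saturated for $f_\nu$, with at most $e$ points. Assume that $W_\nu\to W\subset V_\chi$ and that $f-g$ is $m$-flat on $W^\circ$. Then there are $a_\nu\to0$ in $\mathcal P_m$ such that $g+\chi a_\nu\equiv_kf_\nu$ on $W_\nu$ for large $\nu$.*

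*Proof.* Lemma 3.1, applied to $W_\nu^\circ$, gives $H_\nu(f_\nu-g)\to H(f-g)=0$. Apply Lemma 5.2 to $g+\chi H_\nu(f_\nu-g)$. $\square$

We say that $A\subset\mathcal U\times M_n$ is *accessible* if it has the following two properties.

(A1) If $(f,y)\in A$, $g\in\mathcal U$ and $g=f$ near $\{y\}^*$, then $(g,y)\in A$.

(A2) There is an integer $m$ for which the following holds. Let $\overline A$ be the closure of $A$ in $\mathcal U\times M_n$ with respect to $\mathcal C^m$ convergence on compact sets. If $(f,y)\in\overline A$, then $(0,y)$ lies in the closure of the trace of $A$ in every polynomial family of degree $\ge m$ centred at $f$ with $y\in V_\chi$.

We can increase $m$, so we take it at least equal to the order of $\mathcal U$. A box *avoids* $A$ if it contains no $f$ such that $(f,y)\in A$ for some $y$.

**Lemma 5.4.** *Let $A$ be accessible.*

(1) *If $(f,y)\notin\overline A$ for all $y$, then some box centred at $f$ avoids $A$.*

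(2) *Suppose that, in every analytic polynomial family of sufficiently large degree, the trace of $A$ is subanalytic and its projection to $B$ has measure zero. Then some box in $\mathcal U$ avoids $A$.*

*Proof.* Take a locally finite cover of $M_n$ by compact sets $C_\mu$. Choose functions $\chi_\mu$ with locally finite compact supports such that $C_\mu\subset V_{\chi_\mu}$.

(1) If $g-f$ is small enough in $\mathcal C^m$ on the support of $\chi_\mu$, then $g'=f+\chi_\mu(g-f)$ belongs to $\mathcal U$, and $(g',y)\notin A$ for $y\in C_\mu$. By (A1), the same holds for $g\in\mathcal U$. By local finiteness, all these smallness conditions are satisfied on a box centred at $f$.

(2) The set
$$\mathcal V_\mu=\{f\in\mathcal U:\ (f,y)\notin\overline A\text{ for all }y\in C_\mu\}$$
is open. Take a polynomial family $f+\chi_\mu a$ of large degree, centred at an analytic $f\in\mathcal U$. Let $C\subset V_{\chi_\mu}$ be a compact subanalytic neighbourhood of $C_\mu$. The projection to $B$ of the part of the trace of $A$ in $B\times C$ is subanalytic and of measure zero, hence nowhere dense. For $a$ outside its closure, (A2) gives $f+\chi_\mu a\in\mathcal V_\mu$. So $\mathcal V_\mu$ is dense in $\mathcal U$. By Baire's theorem, some $f$ lies in every $\mathcal V_\mu$, and (1) applies. $\square$

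**Lemma 5.5.** *On a smaller box, the numbers $\#K(f,y)$, $y\in M_n$, are uniformly bounded.*

*Proof.* Let $A$ be the set of $(f,y)$ such that $y$ is the image of at least $N+1$ critical points in $M_{n-1}$. By (G2), it is enough to avoid $A$. Property (A1) follows from (5.1).

To check (A2), let $(f_\nu,y_\nu)\in A$ tend to $(f,y)$. Choose $N+1$ critical points with image $y_\nu$, and let $W_\nu$ be the union of their sets $K$. The $W_\nu$ have bounded cardinality, so we can assume that they converge to a subset of $\{y\}^*$. Lemma 3.1 gives polynomials $b_\nu\to0$ of bounded degree such that $f+\chi b_\nu-f_\nu$ is $k_0$-flat on $W_\nu$. Now apply Lemma 5.2 with $n-1$ in place of $n$. By (5.1), the chosen points remain critical, with image $y_\nu$. Thus $A$ is accessible.

In an analytic polynomial family of large degree, the trace of $A$ is subanalytic, by (G4) and properness. Fix every component of $a$ except $a^{n-1}$. This fixes the level sets of $c$ in $M_{n-1}$. Let $L_0,\dots,L_N$ be components of these sets, of dimensions $l_0,\dots,l_N$. Let $P$ be a component of $M_n$, of dimension $p\le N$.

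For distinct points $z_\alpha\in L_\alpha\cap V_\chi$ mapped to $P$, the $1$-jets of the restrictions to the $L_\alpha$ depend submersively on $(a^{n-1},z_0,\dots,z_N)$. In $\prod J^1(L_\alpha,P)$, the tuples of nonsurjective jets with a common target form a finite union of submanifolds of codimension at least
$$Np+\sum_{\alpha=0}^N(l_\alpha-p+1)=\sum_\alpha l_\alpha+N+1-p>\sum_\alpha l_\alpha .$$
For almost every $a^{n-1}$, no such tuple occurs. The result follows from Fubini's theorem and Lemma 5.4(2). $\square$

We replace $\mathcal U$ by this smaller box, and let $s$ bound $\#K(f,y)$ on $M_1\cup\dots\cup M_n$. A set or function on $\mathcal U\times M_n$ is *$k$-determined* if it is invariant under $\sim_k$.

**Lemma 5.6.** *A $k$-determined set $A$ is accessible. If its traces in all polynomial families of sufficiently large degree are closed, then $\overline A=A$, so its trace in every family is closed.*

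*Proof.* We can assume that $k\ge k_0$. Property (A1) follows from (5.1). For (A2), pass to a subsequence and apply Lemma 5.3 with $g=f$ and $W_\nu=K(f_\nu,y_\nu)$. The second assertion follows from (A2). $\square$

## 6. FINITE DETERMINACY OF REGULARITY

A family is *$k$-ample at* $(t,y)\in T\times M_n$ if, for all $(t',y')$ near $(t,y)$, the derivatives $\partial_uf_{t'}$ realize arbitrary $k$-jets on $K(f_{t'},y')^\circ$. A polynomial family of degree $\ge m(k,s)$ is $k$-ample at every point over $V_\chi$.

We construct functions $c_j:\mathcal U\times M_n\to\{0,\dots,j\}$ by induction on $j$. Each extends $c$ to a labelling of level $n$. We require the following properties, for some $k\ge k_0$ depending on $j$.

(P1) The function $c_j$ is $k$-determined, and is upper semicontinuous in every family.

(P2) If $c_j(f_t,y)<j$, a family which is $k$-ample at $(t,y)$ is regular there. Moreover, the *vertical space*
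$$\{\xi\in T_yM:\ (0,\xi)\text{ is tangent at }(t,y)\text{ to the level set of }c_j\}$$
depends only on the $\sim_k$ class of $(f_t,y)$, and not on the ample family.

(P3) In every analytic polynomial family of sufficiently large degree, each set $\{c_j\ge i\}$ is subanalytic, of codimension at least $i$.

These hold for $c_0=0$. Assume that $c_j$ and $k$ are given. Types and regularity will refer to $c_j$. Put
$$e=(n+1)s,\qquad \ell=m(k+1,e),\qquad d=m(\ell,e).$$

**Lemma 6.1.** *Suppose that $c_j(g,y)=j$, and that some polynomial family $G=(g_a)$ of degree $\ge d$ centred at $g$ is regular at $(0,y)$. Let $F$ be a family which is $k$-ample at $(t,y)$, with $(f_t,y)\sim_\ell(g,y)$. Then $F$ is regular at $(t,y)$, and the vertical spaces of $F$ and $G$ at these points coincide.*

*Proof.* Write $f=f_t$ and $K=K(f,y)=\{x^1,\dots,x^q\}$, where $x^1=y$. Put $\mathbf x=(x^1,\dots,x^q)$. Let $Z_F$ and $Z_G$ be the sets $\{c_j=j\}$ in the two families, and let $\mathcal P$ be the space of polynomials used in $G$.

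We begin with two observations. If $h'\equiv_kh$ on a set containing a point and all its images up to $M_n$, then that point has the same type for $h$ and $h'$. This follows from (5.1) and (P1). Also:

**(6.2)** If $c_j(h,z)=j$ and $h'-h$ is $k$-flat on $K(h,z)^\circ$, then $c_j(h',z)=j$ and $K(h',z)\supset K(h,z)$.

Indeed, Lemma 5.2 gives $b_\nu\to0$ with $(h'+\chi b_\nu,z)\sim_k(h,z)$, for a suitable $\chi$. We pass to the limit using (P1) and Lemma 4.4(1).

*Step 1. The set $Z_G$ is defined by a submanifold of a jet space.* By (R1) for $G$, the points of $K(g_a,y')$, for $(a,y')\in Z_G$, define a germ of a submanifold
$$\Gamma_G=\{(a,x^1(a,y'),\dots,x^q(a,y'))\}\subset\mathcal P\times M^q$$
at $(0,\mathbf x)$. It is a graph over $Z_G$. The mapping
$$J_G(a,\mathbf z)=\big(z^1,j^kg_a(z^2),\dots,j^kg_a(z^q)\big)$$
is a submersion at $(0,\mathbf x)$. By (6.2) and (R1), $\Gamma_G$ is locally a union of fibres of $J_G$. Hence $\Gamma_G=J_G^{-1}(Q)$ for a germ of a submanifold $Q$.

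*Step 2. Condition (R1) for $F$.* Define $J_F(t',\mathbf z)$ in the same way. Then $J_F(t,\mathbf x)=J_G(0,\mathbf x)$. By ampleness, $J_F$ is a submersion at $(t,\mathbf x)$. So $\Gamma_F=J_F^{-1}(Q)$ is a germ of a submanifold.

Let $(t_\nu,y_\nu)\in Z_F$ tend to $(t,y)$. Along a subsequence, the sets $K(f_{t_\nu},y_\nu)$ converge to a subset of $K$. Lemma 5.3 gives $a_\nu\to0$ with
$$(g_{a_\nu},y_\nu)\sim_k(f_{t_\nu},y_\nu).$$
Thus $(a_\nu,y_\nu)\in Z_G$. Since the sequence was arbitrary, we conclude the following. For $(t',y')\in Z_F$ near $(t,y)$, the set $K(f_{t'},y')$ has exactly $q$ points. They form a tuple $\mathbf z$ such that $(t',\mathbf z)\in\Gamma_F$, and $\mathbf z\to\mathbf x$ as $(t',y')\to(t,y)$.

Conversely, let $(t',\mathbf z)\in\Gamma_F$ be near $(t,\mathbf x)$. There is a small $a$ with $J_G(a,\mathbf z)=J_F(t',\mathbf z)$, so $(a,\mathbf z)\in\Gamma_G$. By (6.2), $(t',z^1)\in Z_F$, and $K(f_{t'},z^1)$ contains the $q$ points $z^\alpha$. It therefore consists of these points. Consequently $(f_{t'},z^1)\sim_k(g_a,z^1)$, and the type of each $z^\alpha$ is constant on $\Gamma_F$. We have shown that the germ of $Z_F$ is the projection of $\Gamma_F$.

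Let $\lambda:T_tT\to\mathcal P$ be any linear mapping such that
$$\lambda u-\partial_uf_t\ \text{ is $k$-flat on }K^\circ\text{ for all }u.\tag{6.3}$$
Since $f-g$ is $(k+1)$-flat on $K^\circ$, we have $dJ_F=dJ_G\circ(\lambda\times\mathrm{id})$ at the base points. It follows that $\lambda\times\mathrm{id}$ is transverse to $T\Gamma_G$, and that
$$T\Gamma_F=(\lambda\times\mathrm{id})^{-1}(T\Gamma_G).$$
Because $\Gamma_G$ is a graph over $Z_G$, the projection $\Gamma_F\to T\times M_n$ is an immersion, with image of codimension $j$. This proves (R1) and the equality of the vertical spaces. Projecting to $\mathcal P$ and the $\alpha$-th factor of $M^q$, we also get:

**(6.4)** The mapping $\lambda\times\mathrm{id}:T_tT\times T_{x^\alpha}M\to\mathcal P\times T_{x^\alpha}M$ is transverse to $T_{(0,x^\alpha)}Z_G^\alpha$.

By (P2), condition (R1) now holds at every point of a neighbourhood of $(t,y)$. Lemma 4.4 applies above this neighbourhood. In particular, the classes there are submanifolds.

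*Step 3. Condition (b) at $(t,x^\alpha)$.* Let $S$ be a class of $F$. Take points $(t_\nu,x_\nu)\in S$ and $(t'_\nu,x'_\nu)\in Z_F^\alpha$, at distance $\rho_\nu>0$, both tending to $(t,x^\alpha)$. Suppose that
$$\rho_\nu^{-1}(t_\nu-t'_\nu,\ x_\nu-x'_\nu)\to(u,\xi),\qquad \tau_\nu:=T_{(t_\nu,x_\nu)}S\to\tau.$$
We must show that $(u,\xi)\in\tau$.

Let $y'_\nu\in M_n$ be the point which $x'_\nu$ lies above. Put
$$W_\nu=W(f_{t_\nu},x_\nu),\qquad W'_\nu=K(f_{t'_\nu},y'_\nu).$$
Their union has at most $e$ points. By Lemma 4.4(1) and Step 2, it converges to $K$ along a subsequence. Let $H_\nu,H$ be the operators of Lemma 3.1 for the sets $(W_\nu\cup W'_\nu)^\circ$ and the order $k+1$. Then $H(f-g)=0$. By Lemma 5.2, we can choose
$$a_\nu=H_\nu(f_{t_\nu}-g)+o(\rho_\nu),\qquad a'_\nu=H_\nu(f_{t'_\nu}-g)+o(\rho_\nu)$$
so that $g_{a_\nu}\equiv_{k+1}f_{t_\nu}$ on $W_\nu$ and $g_{a'_\nu}\equiv_{k+1}f_{t'_\nu}$ on $W'_\nu$.

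Both $a_\nu$ and $a'_\nu$ tend to $0$. The points $(a_\nu,x_\nu)$ lie in the class $S_G$ of $G$ which has the type of $S$, and $(a'_\nu,x'_\nu)\in Z_G^\alpha$. We can assume that the planes $\tau_\nu^G=T_{(a_\nu,x_\nu)}S_G$ converge to a plane $\tau^G$. By Lemma 4.4(2), $\tau$ and $\tau^G$ have the same codimension.

Put $\lambda_\nu v=H_\nu(\partial_vf_{t_\nu})$ and $\lambda v=H(\partial_vf_t)$. Then $\lambda_\nu\to\lambda$, and $\lambda$ satisfies (6.3). Since the same operator $H_\nu$ was used for $a_\nu$ and $a'_\nu$,
$$\frac{a_\nu-a'_\nu}{\rho_\nu}=H_\nu\Big(\frac{f_{t_\nu}-f_{t'_\nu}}{\rho_\nu}\Big)+o(1)\longrightarrow\lambda u.$$
Conditions (b) and (a) for $G$ give
$$(\lambda u,\xi)\in\tau^G,\qquad T_{(0,x^\alpha)}Z_G^\alpha\subset\tau^G.\tag{6.5}$$
(The first assertion is trivial if the vector is zero.)

We claim that
$$(\lambda_\nu\times\mathrm{id})(\tau_\nu)\subset\tau_\nu^G.\tag{6.6}$$
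Fix $\nu$. Take a curve $(t(\sigma),x(\sigma))$ in $S$ through $(t_\nu,x_\nu)$, with velocity $(v,\eta)$ at $\sigma=0$. The set $W(\sigma)=W(f_{t(\sigma)},x(\sigma))$ consists of distinct smoothly moving points. On $W_\nu^\circ$, the difference $f_{t_\nu}-g_{a_\nu}$ is $(k+1)$-flat, and $\partial_vf_{t_\nu}-\lambda_\nu v$ is $k$-flat. Hence the $k$-jets of
$$f_{t(\sigma)}-g_{a_\nu+\sigma\lambda_\nu v}$$
on $W(\sigma)^\circ$ are $O(\sigma^2)$. Since the points stay distinct, these jets are realized by an element of $\mathcal P$ of size $O(\sigma^2)$. Lemma 5.2 then gives
$$a(\sigma)=a_\nu+\sigma\lambda_\nu v+O(\sigma^2)$$
such that $g_{a(\sigma)}\equiv_kf_{t(\sigma)}$ on $W(\sigma)$. Thus $(a(\sigma),x(\sigma))\in S_G$. The limit $(\lambda_\nu v,\eta)$ of the difference quotients is tangent to $S_G$, which proves (6.6).

Passing to the limit, we get $\tau\subset(\lambda\times\mathrm{id})^{-1}(\tau^G)$. By (6.4) and (6.5), $\lambda\times\mathrm{id}$ is transverse to $\tau^G$. So the two sides of this inclusion have the same codimension, and are equal. Now (6.5) gives $(u,\xi)\in\tau$.

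*Step 4. Nearby points.* As $(t',y')\in Z_F$ tends to $(t,y)$, the $q$ points of $K(f_{t'},y')$ tend to the $q$ distinct points of $K$. The $\ell$-jets of $f_{t'}-g$ on $K(f_{t'},y')^\circ$ tend to zero. By interpolation and Lemma 5.2, there are $a\to0$ such that $(g_a,y')\sim_\ell(f_{t'},y')$. For $(t',y')$ close enough to $(t,y)$, the family $G$ is regular at $(a,y')$. Recentre $G$ at $g_a$, and apply Steps 1–3 at $(t',y')$. This proves (R2). $\square$

Define $c_{j+1}(f,y)=j+1$ if $c_j(f,y)=j$ and no polynomial family of degree $\ge d$ centred at $f$, with $y\in V_\chi$, is regular at $(0,y)$. Put $c_{j+1}=c_j$ elsewhere.

**Lemma 6.7.** *The function $c_{j+1}$ satisfies (P1)–(P3), with $\ell$ in place of $k$.*

*Proof.* By Lemma 6.1, $c_{j+1}$ is $\ell$-determined. The same lemma shows that, in any polynomial family of degree $\ge d$, the set $\{c_{j+1}=j+1\}$ consists exactly of the points of $\{c_j=j\}$ at which that family is not regular. This set is closed, so Lemma 5.6 gives (P1).

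In any family, $c_{j+1}=c_j$ near each point where $c_{j+1}\le j$. So (P2) follows from the inductive hypothesis and Lemma 6.1.

For (P3), take an analytic polynomial family of large degree. Work over one component $X$ of $B\times(V_\chi\cap M_n)$, and put $\delta=\dim X-j$. The set $Z=X\cap\{c_j=j\}$ is closed and subanalytic, of dimension $\le\delta$. Put
$$\Sigma=\{(a,x):\ x\in K(f_a,y)\text{ for some }(a,y)\in Z\}.$$
By (G4), $\Sigma$ and the classes are subanalytic. The natural mapping $p:\Sigma\to Z$ is proper, with finite fibres. Hence $\dim\Sigma\le\delta$.

Let $\Sigma_1$ be the complement in $\Sigma$ of the set of points near which $\Sigma$ is a $\delta$-dimensional submanifold of constant type, immersed by $p$. By (2.2), $\Sigma_1$ is closed and subanalytic. It has dimension $<\delta$, since $p$ has finite fibres. Note that $\Sigma$ contains $Z$ as its part in $X$. By properness, (R1) holds at a point of $Z$ exactly when that point is not in $p(\Sigma_1)$.

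Above $X\setminus p(\Sigma_1)$, the classes are therefore submanifolds, by (P2) and Lemma 4.4. Let $\Sigma_2$ be the set of points of $\Sigma$ above $X\setminus p(\Sigma_1)$ at which some class is not (b)-regular over $\Sigma$. Locally, a class either contains $\Sigma$, in which case (b) is automatic, or is disjoint from it. By (2.3), $\Sigma_2$ is subanalytic of dimension $<\delta$.

The nonregular points of $Z$ form the closure of $p(\Sigma_1\cup\Sigma_2)$. This is subanalytic, of codimension at least $j+1$ in $X$. $\square$

*Proof of Proposition 4.3.* Extend $c$ to $M_n$ by $c_{N+1}$, and let $k$ be the corresponding integer. Let $A$ be the set of $(f,y)$ such that either $c(f,y)=N+1$, or $c(f,y)\le N$ and the vertical space has codimension less than $c(f,y)$. This set is $k$-determined, hence accessible.

In an analytic polynomial family of large degree, the trace of $A$ is subanalytic. It is the union of $\{c=N+1\}$, which has dimension less than $\dim B$, and the sets where the other level sets fail to project submersively to $B$. By Sard's theorem, its projection has measure zero. By Lemma 5.4(2), we can replace $\mathcal U$ by a box which avoids $A$.

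To verify (G1), take any family $F$ in this box and a point $(t,y)\in T\times M_n$. Choose $\chi$ with $y\in V_\chi$, and form the enlarged family
$$f_{t'}+\chi a,\qquad a\in\mathcal P_{m(k,s)}.$$
It lies in the box for $(t',a)$ near $(t,0)$, because $\chi$ has compact support. It is $k$-ample, so it is regular near $(t,0,y)$ by (P2). Since $A$ is avoided, its level sets project submersively to the parameter space. So do its classes, by Lemma 4.4(3). The slice $a=0$ is thus transverse to all these manifolds. Conditions (R1) and (R2), and submersivity over $T$, pass to the slice. This proves (G1).

Taking $T$ to be a point shows that $E(f,y)$ is the vertical space. So (G3) follows from (P1) and (P2). Finally, (G2) is Lemma 5.5, and (G4) follows from (P3). $\square$

## 7. PROOFS OF THEOREMS 1.2 AND 1.3

*Proof of Theorem 1.3.* Let $\mathcal O$ be a neighbourhood of a proper chain $\varphi$. Begin with a box so small that $\bar f\in\mathcal O$ for all its elements. Repeated application of Proposition 4.3 gives a smaller box $\mathcal U$ with a good labelling $c$ of level $r$. Let $f$ be its centre.

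Let $\Pi_z$ denote orthogonal projection onto the normal space of $M$ at $z$. For a chain $\psi$ near $\bar f$, put
$$g_\psi(x)=\psi(x)+\Pi_{\psi(x)}\big(f(x)-\bar f(x)\big).\tag{7.1}$$
Then $g_\psi$ depends continuously on $\psi$, and $g_{\bar f}=f$. For $\psi$ in an open neighbourhood $\mathcal N\subset\mathcal O$ of $\bar f$, we have $g_\psi\in\mathcal U$ and $\pi\circ g_\psi=\psi$. Formula (7.1) lifts smooth families in $\mathcal N$ to families in $\mathcal U$, and Proposition 4.6 applies. $\square$

*Proof of Theorem 1.2.* We may append a proper smooth function to the chain, since stability of the longer chain implies stability of the shorter one. So we can assume that $M_r=\mathbb R$. Take $\mathcal U$, $c$ and $f$ as above. We show that $\bar f$ is topologically stable. The projection of $T\times\mathbb R$ to $T$ is not proper, so we apply Theorem 2.1 over compact intervals and then glue.

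By (G1), the set $\{y\in\mathbb R:c(f,y)>0\}$ is closed and discrete. Outside it, choose an increasing sequence $(y_\mu)_{\mu\in\mathbb Z}$ tending to $\pm\infty$ as $\mu\to\pm\infty$. The set
$$\{(g,y_\mu):\ g\in\mathcal U,\ \mu\in\mathbb Z,\ c(g,y_\mu)>0\}$$
is $k$-determined for some $k$, and has closed traces. By Lemmas 5.6 and 5.4(1), with $n=r$, we can shrink $\mathcal U$ about $f$ so that $c(g,y_\mu)=0$ for all $g\in\mathcal U$ and all $\mu$.

If $\psi$ is close enough to $\bar f$, then
$$f_t=f+t(g_\psi-f),\qquad t\in T=(-2,2),$$
is a family in $\mathcal U$, with $\bar f_0=\bar f$ and $\bar f_1=\psi$. Stratify it by Proposition 4.6. Each line $T\times\{y_\mu\}$ lies in the open stratum of $T\times\mathbb R$. The strata above it therefore map submersively to $T\times\mathbb R$, and cutting along these lines preserves the conditions of Whitney and Thom.

Put $I_\mu=[y_\mu,y_{\mu+1}]$. Theorem 2.1 applies to the part of the family above $T\times I_\mu$. It gives equivalences $\Phi_\mu^t$ from the part of $\bar f$ above $I_\mu$ to the part of $\bar f_t$ above $I_\mu$. They depend continuously on $t\in[0,1]$, and $\Phi_\mu^0=\mathrm{id}$. In particular, they fix the endpoints of $I_\mu$.

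On the fibre of $\bar f$ above $y_{\mu+1}$, the mappings
$$\kappa^t=(\Phi_\mu^t)^{-1}\circ\Phi_{\mu+1}^t$$
form an isotopy of automorphisms of the fibre chain, with $\kappa^0=\mathrm{id}$. By Theorem 2.1 again, $\bar f$ is the product of this fibre chain with a small interval about $y_{\mu+1}$. Choose a continuous function $\theta$, with values in $[0,1]$ and compact support in this interval, such that $\theta(y_{\mu+1})=1$. In the product, the formula
$$(z,y)\mapsto\big(\kappa^{\theta(y)t}(z),y\big)$$
defines automorphisms. They extend by the identity to the whole part of $\bar f$ above $I_\mu$.

Precompose $\Phi_\mu^t$ with these automorphisms. This leaves it unchanged above $y_\mu$, and makes it agree with $\Phi_{\mu+1}^t$ above $y_{\mu+1}$. The parts above the $I_\mu$ form locally finite closed covers of the $M_i$. The modified equivalences therefore glue to isotopies $h_i^t$ of the $M_i$, with $h_i^0=\mathrm{id}$ and
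$$\bar f_t\circ h_i^t=h_{i+1}^t\circ\bar f\quad\text{on }M_i.$$
At $t=1$, this shows that $\psi$ is topologically equivalent to $\bar f$. Thus every neighbourhood $\mathcal O$ of $\varphi$ contains a topologically stable chain. $\square$

## REFERENCES

1. N. A. Baas, *Structural stability of composed mappings*, preprints, Institute for Advanced Study, Princeton, 1974.
2. E. Bierstone, P. D. Milman, *Semianalytic and subanalytic sets*, Inst. Hautes Études Sci. Publ. Math. **67** (1988), 5–42.
3. E. Bierstone, P. D. Milman, W. Pawłucki, *Composite differentiable functions*, Duke Math. J. **83** (1996), 607–620.
4. C. de Boor, *Divided differences*, Surv. Approx. Theory **1** (2005), 46–69.
5. J.-P. Dufour, *Sur la stabilité des diagrammes d'applications différentiables*, Ann. Sci. École Norm. Sup. (4) **10** (1977), 153–174.
6. C. G. Gibson, K. Wirthmüller, A. A. du Plessis, E. J. N. Looijenga, *Topological Stability of Smooth Mappings*, Lecture Notes in Math. 552, Springer, 1976.
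7. G. Glaeser, *L'interpolation des fonctions différentiables de plusieurs variables*, in: Proceedings of Liverpool Singularities Symposium II, Lecture Notes in Math. 209, Springer, 1971, 1–33.
8. M. Golubitsky, V. Guillemin, *Stable Mappings and Their Singularities*, Springer, 1973.
9. H. Hironaka, *Subanalytic sets*, in: Number Theory, Algebraic Geometry and Commutative Algebra, Kinokuniya, Tokyo, 1973, 453–493.
10. M. W. Hirsch, *Differential Topology*, Springer, 1976.
11. S. Ichiki, *Non-density of $C^0$-stable mappings on non-compact manifolds*, arXiv:2301.01553.
12. J. N. Mather, *Stratifications and mappings*, in: Dynamical Systems (Salvador, 1971), Academic Press, 1973, 195–232.
13. J. N. Mather, *How to stratify mappings and jet spaces*, in: Singularités d'Applications Différentiables, Lecture Notes in Math. 535, Springer, 1976, 128–176.
14. J. N. Mather, *Notes on topological stability*, Bull. Amer. Math. Soc. **49** (2012), 475–506.
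15. I. Nakai, *Topological stability theorem for composite mappings*, Ann. Inst. Fourier (Grenoble) **39** (1989), 459–500.
16. I. Nakai, *Nice dimensions for the $I_0$ equivalence relation of diagrams of map germs*, Pacific J. Math. **147** (1991), no. 2.
17. S. Smale, *Structurally stable systems are not dense*, Amer. J. Math. **88** (1966), 491–496.
18. M. Tamm, *Subanalytic sets in the calculus of variation*, Acta Math. **146** (1981), 167–199.
19. R. Thom, *Local topological properties of differentiable mappings*, in: Differential Analysis (Bombay, 1964), Oxford Univ. Press, 1964, 191–202.
20. R. Thom, *Ensembles et morphismes stratifiés*, Bull. Amer. Math. Soc. **75** (1969), 240–284.
21. A. N. Varchenko, *Local topological properties of differentiable mappings*, Math. USSR-Izv. **8** (1974), 1033–1082.
22. J.-L. Verdier, *Stratifications de Whitney et théorème de Bertini–Sard*, Invent. Math. **36** (1976), 295–312.
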